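\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newcommand{\Cat}{\mathrm{Cat}}

\begin{document}

\title{On the non-uniqueness of hyperfinite $A_\infty$-subfactors at every large real index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that for every real number $\lambda\geq 144$, the hyperfinite II$_1$ factor has continuum many non-isomorphic irreducible subfactors of index $\lambda$ with Temperley--Lieb--Jones standard invariant. They are obtained by twisting a reducible subfactor with a divergent infinite product of unitaries. They are distinguished by an angle between central sequence algebras, whose cosine can be prescribed freely in $[2\sqrt2/3,1]$.
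\end{abstract}

\section*{Introduction}

In 1983, Jones (\cite{Jo1}) attached to an inclusion $N\subset M$ of II$_1$ factors its index $[M:N]$ and, when this is finite, a tower $N\subset M\subset M_1\subset\cdots$. The relative commutants in this tower form the \emph{standard invariant}. Popa (\cite{Po1}) proved that a subfactor of the hyperfinite II$_1$ factor $R$ is determined by its standard invariant when the latter is strongly amenable.

Popa conjectures that uniqueness fails in the absence of amenability, and suggests that there may then be uncountably many realizations (\cite{Po2}, Conjecture 6.3.3). Continuous families of irreducible subfactors of $R$ with a common standard invariant were found at index 6 by Bisch, Nicoara and Popa (\cite{BNP}), and unclassifiably large ones by Brothier and Vaes (\cite{BV}). These subfactors come from group actions, and are distinguished by rigidity theorems for the actions.

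No group is available for the smallest non-amenable standard invariant, the Temperley--Lieb--Jones invariant of index $\lambda>4$. Subfactors with this invariant are called \emph{$A_\infty$-subfactors}. The introduction of \cite{BV} records two open problems about them: for which $\lambda$ do they exist inside $R$, and are they then unique? There has been very recent progress on both. It is shown in \cite{HL} that every real number $\mu\geq16$ is the index of an irreducible subfactor of $R$. In \cite{NI}, non-isomorphic hyperfinite $A_\infty$-subfactors of equal index are obtained by means of commuting squares, central sequences and angles. To our knowledge, non-uniqueness has so far been proved only at special values of the index. Finite dimensional commuting squares, in particular, only give algebraic indices.

In this article, we settle the uniqueness problem for all real $\lambda\geq144$. More precisely, let $\mu$ be the index of \emph{any} irreducible finite index subfactor of $R$, and let $\rho\in[2\sqrt2/3,1]$. We construct a hyperfinite $A_\infty$-subfactor of index $9\mu$ for which the angle between the two central sequence algebras has cosine $\rho$. Nothing is assumed about the standard invariant or the origin of the given subfactor. The result of \cite{HL} enters only at the very end, to supply the values of $\mu$.

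The method is modelled on De Commer's construction of a non-compact cocycle twist of a compact quantum group (\cite{DC}). He takes unitaries which respect the structure up to summable $L^2$-errors. Their infinite product diverges, but the associated coboundaries converge in the strong$^*$ topology, and the limit loses a property shared by all finite stages. We do the same with unitaries $z_k\in M$ which almost commute with $N$ and almost preserve the conditional expectation onto $N$. Every finite stage is a unitary conjugate of one reducible subfactor, but the limit is an $A_\infty$-subfactor. By also arranging that $\|z_k-1\|\to0$, we keep exact control of the angle.

Several other ingredients are borrowed. Infinite products of inner actions are a classical source of subfactors and outer actions (\cite{Wa}, \cite{Va}), and \cite{HL} also works with a unitarity condition that holds up to small errors. Central sequences in subfactors were studied in \cite{Bi}, and the use of angles for the present problem is due to \cite{NI}. Bernoulli shifts of non-amenable groups were used to control central sequences in \cite{Jo2}. The weights in Lemma \ref{LemGap} are Ozawa's (\cite{Oz}), Lemma \ref{LemFree} adapts Connes' argument on centrally trivial automorphisms (\cite{Co1}), and Lemma \ref{LemGraph} is an easy relative of the results in \cite{AW}.

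There are two sections. \emph{The first} recalls some facts on subfactors, and introduces the angle and the elements by which we twist. \emph{The second} constructs the initial subfactor, shows that it admits enough twists to remove all non-trivial relative commutants, passes to the limit, and computes the angle.

\textit{Remarks on notation:} All factors other than ultrapowers have separable predual. We write $\tau$ for the normalized trace, $\|\cdot\|_2$ for its norm, and $E_N$ both for the trace preserving conditional expectation onto $N$ and for the corresponding projection on $L^2(M)$. We fix a free ultrafilter $\omega$ on $\mathbb N$, write $M^\omega$ and $H^\omega$ for tracial and Hilbert space ultrapowers, and put $M_\omega=M'\cap M^\omega$. The symbol $\odot$ is the algebraic tensor product over $\mathbb C$. For a unitary $z\in M$ and $\xi\in M^{\odot r}$, the expression $z^*\xi z$ means that every leg of $\xi$ is conjugated. The $r$-th Catalan number is $\Cat_r$.

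\section{Subfactors and central sequences}

Let $N\subset M$ be II$_1$ factors. Pimsner and Popa (\cite{PP}) showed that
\begin{equation}\label{EqPP}
[M:N]^{-1}=\inf\{\|E_N(x)\|_2^2/\|x\|_2^2 \mid 0\neq x\in M^+\}.
\end{equation}
Suppose from now on that the index $\lambda$ is finite. Then $M$ contains a projection $e$ with $E_N(e)=\lambda^{-1}$, at which the infimum is attained.

The following facts are standard (see \cite{JS}). Let $H_r=H_r(N)$ be the $N$-bimodule $L^2(M)^{\otimes_N r}$. Write $[\xi]$, or $[\xi]_N$, for the image of $\xi\in M^{\odot r}$ in $H_r$. The inner product of $[x_1\otimes\cdots\otimes x_r]$ with $[y_1\otimes\cdots\otimes y_r]$ is
\begin{equation}\label{EqInner}
\tau\big(y_r^*E_N(\cdots y_2^*E_N(y_1^*x_1)x_2\cdots)x_r\big)
=\tau\big(x_1E_N(\cdots x_{r-1}E_N(x_ry_r^*)y_{r-1}^*\cdots)y_1^*\big).
\end{equation}
The vectors $[\xi]$ are precisely the bounded vectors, so they are preserved by bimodule maps.

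Let $C_r=C_r(N)$ be the space of $N$-central vectors in $H_r$, and $\Pi=\Pi_N$ the projection onto it. This projection is a strong limit of averages $\eta\mapsto\frac1m\sum_{i=1}^m u_i\eta u_i^*$ over unitaries $u_i\in N$. The space $C_r$ consists of bounded vectors, and is isomorphic to the finite dimensional algebra $N'\cap M_{r-1}$, where $M_0=M$. If $\lambda\geq4$, the Jones projections generate a subalgebra of dimension $\Cat_r$ in the latter.

\begin{Def}
A subfactor of finite index $\lambda\geq 4$ is an \emph{$A_\infty$-subfactor} if $\dim C_r=\Cat_r$ for all $r\geq1$.
\end{Def}

Such a subfactor is irreducible, and its standard invariant depends only on $\lambda$.

\begin{Def}
We put
\[\kappa(N\subset M)=\sup\ \limsup_{n}\|E_N(y_n)\|_2,\]
the supremum being taken over all norm bounded central sequences $(y_n)$ of $M$ with $\tau(y_n)=0$ and $\|y_n\|_2\leq1$.
\end{Def}

This is the cosine of the angle between the trace zero parts of $N_\omega$ and $M_\omega$. It is clearly an isomorphism invariant of the inclusion.

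We now come to the elements by which we will twist.

\begin{Def}
A self-adjoint element $h=(h_n)\in N'\cap M^\omega$ is \emph{admissible} if $h_n\to0$ weakly along $\omega$, and
\[E_{N^\omega}(e^{-ith}xe^{ith})=E_N(x),\qquad \forall x\in M,\ t\in\mathbb R.\]
\end{Def}

Let $h=(h_n)\in N'\cap M^\omega$ and $1\leq s\leq 2r$. We define $h_{(s)}[x_1\otimes\cdots\otimes x_r]\in H_r^\omega$ by replacing $x_k$ with $h_nx_k$ if $s=2k-1$, and with $x_kh_n$ if $s=2k$. Since $h$ commutes with $N$, the two formulas in (\ref{EqInner}) give, for self-adjoint $h$,
\begin{equation}\label{EqIns}
\|h_{(s)}[\xi]\|^2=\langle (h^2)_{(s)}[\xi],[\xi]\rangle,\qquad \xi\in M^{\odot r}.
\end{equation}
In particular $h_{(s)}$ is well defined on bounded vectors. We put
\[\partial_h=\sum_{s=1}^{2r}(-1)^sh_{(s)},\qquad K_r=\{\xi\in C_r\mid \partial_h\xi=0\textrm{ for all admissible }h\}.\]
The dimension of $K_r$ will bound the number of central vectors which survive the twisting.

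\section{The index does not determine a hyperfinite $A_\infty$-subfactor}

Let $G$ be the free product of three groups of order two, with generators $g_1,g_2,g_3$. We call $1,2,3$ \emph{colours}. The Cayley graph of $G$ is a 3-regular tree, in which the edge from $v$ to $vg_a$ has colour $a$. For a non-empty countable $G$-set $I$, let $\rho(I)$ be the norm of $\frac13(g_1+g_2+g_3)$ on $l^2(I)$. By Kesten's classical computation, $\rho(G)=2\sqrt2/3$.

\begin{Lem}\label{LemGraph}
Every number in $[2\sqrt2/3,1]$ is of the form $\rho(I)$.
\end{Lem}

\begin{proof}
Disjoint unions give suprema, so it is enough to obtain a dense set of values. We view $G$-sets as edge-coloured graphs, with adjacency operator $A=g_1+g_2+g_3$. Fix $n\geq3$. As $G$ is residually finite, it has a finite quotient whose Cayley graph has girth larger than $n$. For this graph $\|A\|=3$.

To \emph{cut} an edge $\{x,x'\}$ of colour $a$, we delete it, and join each of $x,x'$ by an edge of colour $a$ to a new copy of one half of the tree. Suppose that more than $n$ of the original edges are still uncut. Take a unit vector $f\geq0$ with $\langle Af,f\rangle\geq\|A\|-1/n$. Since $\langle Af,f\rangle\leq3$, one of these edges satisfies $2f(x)f(x')\leq3/n$. Cutting it lowers $\|A\|$ by at most $4/n$. When only $n$ original edges remain, there are no cycles, and $\|A\|=2\sqrt2$. So on the way, $\|A\|$ comes within $4/n$ of every point of $[2\sqrt2,3]$.
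\end{proof}

\emph{We now fix a number $\rho\in[2\sqrt2/3,1]$, and a number $\mu<\infty$ which is the index of an irreducible subfactor of $R$. We put $\lambda=9\mu$.}

Choose $I$ with $\rho(I)=\rho$. Consider the $G$-sets $J^0=G$, $J^1=G\sqcup(I\times\mathbb N)$ and $J=J^0\sqcup J^1$, so that $\rho(J)=\rho$. Form the tracial infinite tensor products
\[P_0=\bigotimes_{J^0}M_2(\mathbb C),\qquad P_1=\bigotimes_{J^1}M_2(\mathbb C),\qquad P=P_0\otimes P_1.\]
Let $\theta_a$ be the involutive automorphism of $P$ which permutes the tensor factors by $g_a$. Choose an irreducible subfactor $Q_0\subset P_0$ of index $\mu$, and put $Q=Q_0\otimes P_1$. With $e_{ab}$ the usual matrix units and $p_a=e_{aa}\otimes1$, define
\[M=M_3(\mathbb C)\otimes P,\qquad \pi(x)=\sum_{a}e_{aa}\otimes\theta_a(x)\quad(x\in P),\qquad N=\pi(Q).\]
Each right $N$-module $L^2(M)p_a$ has dimension $3\mu$, so $[M:N]=\lambda$. Both $N$ and $M$ are hyperfinite (\cite{Co2}). We have $p_a\in N'\cap M$, and
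\begin{equation}\label{EqExp}
E_{\pi(P)}(x)=\pi\Big(\frac13\sum_a\theta_a(x_{aa})\Big),\qquad x=(x_{ab})\in M.
\end{equation}

\begin{Lem}\label{LemAdm}
\begin{enumerate}
\item If $x$ is a self-adjoint element of trace zero in $N_\omega$ or in $M_\omega$, then $p_bx$ is admissible for each colour $b$.
\item For colours $b\neq c$, there is a unitary $U\in P^\omega$ such that $h^{bc}=e_{cb}\otimes U+e_{bc}\otimes U^*$ is admissible.
\end{enumerate}
\end{Lem}

\begin{proof}
A central sequence of trace zero in a factor tends weakly to zero. Further $e^{itp_bx}=1-p_b+p_bu$ with $u=e^{itx}$, and $E_{N^\omega}$ vanishes on $p_aM^\omega p_{a'}$ for $a\neq a'$. So we only need $E_{N^\omega}(u^*yu)=E_N(y)$ for $y\in p_bMp_b$. If $x\in M_\omega$, then $u^*yu=y$. If $x\in N_\omega$, then $E_{N^\omega}(u^*yu)=u^*E_N(y)u=E_N(y)$.

For the second part, note that all non-zero powers of $\sigma=\theta_c\theta_b$ are outer. By Connes (\cite{Co1}), all automorphisms of $R$ with this property are outer conjugate. Hence $\sigma=\mathrm{Ad}\,u\circ\sigma_0$, where $\sigma_0$ is an infinite tensor product of inner automorphisms of matrix algebras, for some tensor decomposition of $P$. The partial products of the implementing unitaries give a $\sigma_0$-invariant unitary $U_0\in P^\omega$ which implements $\sigma_0$ on $P$. Then $U=uU_0$ satisfies
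\[Ux=\sigma(x)U\quad(x\in P),\qquad \sigma(U)=u\sigma_0(u)U_0u^*=U.\]
Therefore $h=h^{bc}$ commutes with $\pi(P)$. The weak limit of $U$ intertwines the identity with $\sigma$, so it is zero.

Put $p=p_b+p_c$. Then $h^2=p$ and $e^{ith}=1-p+p\cos t+ih\sin t$. For $x\in pMp$ we have
\begin{gather*}
(hxh)_{cc}=\sigma(x_{bb}),\qquad x_{cc}=\sigma((hxh)_{bb}),\\
(hx)_{cc}=\sigma((xh)_{bb}),\qquad (xh)_{cc}=\sigma((hx)_{bb}).
\end{gather*}
Since $\theta_c\sigma=\theta_b$, formula (\ref{EqExp}) shows that $E_{\pi(P)^\omega}$ vanishes on $hxh-x$ and on $hx-xh$. It also vanishes on $pM^\omega(1-p)$ and $(1-p)M^\omega p$. Hence it vanishes on $e^{-ith}xe^{ith}-x$ for all $x\in M$, and so does $E_{N^\omega}$.
\end{proof}

Our next aim is to bound $\dim K_r$. Let $X={}_NL^2(M)_M$ and $\bar X={}_ML^2(M)_N$, so that
\[H_r=X\otimes_M\bar X\otimes_NX\otimes_M\cdots\otimes_M\bar X\qquad(2r\textrm{ factors}).\]
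The map $h_{(s)}$ multiplies the $s$-th factor by $h$, on the side where $N$ acts. We have $X=\bigoplus_aX_a$ with $X_a=p_aX$, and each $X_a$ is irreducible because $Q'\cap P=\mathbb C$. Accordingly $H_r=\bigoplus_wH_w$, where $w$ runs over the words of length $2r$ in the three colours. We write $\xi_w$ for the components of a vector $\xi$.

A word $w$ describes a path in the tree, starting at the identity. Call its end point $g_w$, and say that $w$ is \emph{closed} if $g_w$ is the identity. As a $P_1$-bimodule, $H_w$ is a multiple of $L^2(P_1)$ twisted by the shift $g_w$. This shift is outer unless $w$ is closed. So \emph{a central vector has non-zero components only at closed words}.

The \emph{profile} of a closed word is the sequence of distances from the identity along its path. There are $\Cat_r$ profiles, which we order lexicographically. An \emph{arc} of a profile is a pair $(s,t)$, where step $s$ goes away from the identity and step $t$ is the first later step which returns to the previous distance. The two steps of an arc have the same colour. The closed words with a given profile correspond to the colourings of its arcs in which each arc differs in colour from the arc immediately enclosing it.

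Suppose that
\begin{equation}\label{EqMove}
w=w_-\,b\,q\,b\,w_+,\qquad \tilde w=w_-\,c\,q\,c\,w_+
\end{equation}
are closed words with the same profile, which differ in the colour of one arc. Let $v$ be the end point of $w_-$. We say that $w$ and $\tilde w$ differ by a \emph{move} if the path of $w_-$ misses at least one of the vertices $vg_b$ and $vg_c$.

\begin{Lem}\label{LemMoves}
Any two closed words with the same profile are joined by a sequence of moves.
\end{Lem}

\begin{proof}
By the children of a vertex we mean its neighbours which are further from the identity. Consider a closed word $w_-qw_+$, in which $q$ is a succession of complete arcs together with their contents. Suppose that $w_-$ is empty or ends with a step away from the identity, and that it visits no child of its end point $v$. We show by induction on the length of $q$ that every recolouring of $q$ which keeps the profile can be achieved by moves. The lemma is the case where $w_-$ and $w_+$ are empty.

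Write $q=q_1\,b\,q_2\,b$, where the displayed letters form the last outermost arc of $q$.

(i) By induction, $q_1$ can be recoloured at will.

(ii) So can $q_2$. Indeed, first recolour $q_1$ so that none of its outermost arcs has colour $b$. Then $w_-q_1b$ visits no child of $vg_b$, and the induction hypothesis applies to $q_2$.

(iii) The colour $b$ can be changed into any other colour $c$ for which $vg_c$ is a child of $v$. Indeed, give the outermost arcs of $q_2$ the third colour by (ii), and those of $q_1$ the colour $b$ by (i). Then $w_-q_1$ misses $vg_c$, so the change is a move.

Applying (iii), (ii) and (i) in this order gives any desired recolouring.
\end{proof}

Let $s<t$ be positions of opposite parity. Put $B=N$ if $s$ is odd, and $B=M$ if $s$ is even. Write $H_r=\mathcal L\otimes_B\mathcal K\otimes_B\mathcal R$, where $\mathcal K$ is the product of the factors $s,\ldots,t$. Let $\mathcal K_0\subset\mathcal K$ be the sum of all sub-bimodules isomorphic to $L^2(B)$. We denote by $F_{s,t}$ the projection onto $\mathcal L\otimes_B(\mathcal K\ominus\mathcal K_0)\otimes_B\mathcal R$. It preserves each $H_w$. Acting coordinatewise on $H_r^\omega$, it commutes with $h_{(s')}$ whenever $s'\notin[s,t]$.

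\begin{Lem}\label{LemFree}
A bounded vector $\eta\in H_r$ satisfies $F_{s,t}\eta=0$ if and only if $x_{(s)}\eta=x_{(t)}\eta$ for all $x\in B_\omega$.
\end{Lem}

\begin{proof}
For $x\in B_\omega$, the maps $x_{(s)}$ and $x_{(t)}$ multiply $\mathcal K$ by $x$ on the left and on the right. These agree on $\mathcal K_0$, which gives one implication.

Conversely, let $\zeta\in\mathcal K$ be obtained by pairing $\eta$ with bounded vectors of $\mathcal L$ and $\mathcal R$, through their $B$-valued inner products. Since $\eta$ is recovered from such slices by means of Pimsner--Popa bases, it is enough to show that $\zeta\in\mathcal K_0$. As $B_\omega$ commutes with the inner products, $x\zeta=\zeta x$ for all $x\in B_\omega$.

Let $B_1\subset B_2\subset\cdots$ be matrix algebras generating $B$. Then $\|u\zeta-\zeta u\|\to0$ as $j\to\infty$, uniformly over the unitaries $u\in B_j'\cap B$. By averaging, $\zeta$ is a limit of vectors $\zeta_j$ commuting with $B_j'\cap B$. If $f_{kl}$ are matrix units of $B_j$, the vectors $\zeta_{kl}=\sum_if_{ik}\zeta_jf_{li}$ are $B$-central, and $\zeta_j=\sum_{k,l} f_{kl}\zeta_{kl}$. So $\zeta_j\in\mathcal K_0$.
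\end{proof}

\begin{Prop}\label{PropK}
We have $\dim K_r\leq\Cat_r$ for all $r$.
\end{Prop}

\begin{proof}
Fix a profile $D$. Let $K_r^D$ consist of those $\xi\in K_r$ whose components vanish at all words of profile larger than $D$. Let $w_D$ be the word of profile $D$ in which the arc $(s,t)$ has colour 1 for odd $s$ and colour 2 for even $s$. We will show that the map $\xi\mapsto\xi_{w_D}$ has rank at most one on $K_r^D$, and that the vectors in its kernel vanish at all words of profile $D$. Going through the profiles in decreasing order then proves the proposition. So let $\xi\in K_r^D$.

\emph{Step 1: the effect of a move.} Let $w,\tilde w$ as in (\ref{EqMove}) have profile $D$ and differ by a move on the arc $(s,t)$. By symmetry we may assume that $w_-$ misses $vg_c$. Put $h=h^{bc}$ and $w'=w_-\,c\,q\,b\,w_+$. The component of $\partial_h\xi$ at $w'$ is a sum of terms $(-1)^{s'}h_{(s')}\xi_{w''}$, where $w''$ arises from $w'$ by exchanging $b$ and $c$ at the single position $s'$. The positions $s$ and $t$ give $w$ and $\tilde w$. We claim that all other terms vanish, and may assume for this that $w''$ is closed.

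If $s'>t$, the profile of $w''$ agrees with $D$ before step $t$ and exceeds it at step $t$. So $\xi_{w''}=0$.

Suppose that $s'<t$ and $s'\neq s$. Let step $s'$ of $w'$ go from $v'$ to $v'g_a$, where $\{a,a'\}=\{b,c\}$. Since $w$ and $w''$ are closed,
\[vg_cg_bv^{-1}=g_{w'}=v'g_ag_{a'}v'^{-1}.\]
This element translates the tree along the line through $v$ with colours $b,c$, in the direction from $v$ to $vg_c$. Hence step $s'$ of $w'$ lies on that line and points in that direction. The subword $q$ uses no edge of the line, as its outermost arcs have the third colour. So $s'<s$. Since $w_-$ misses $vg_c$, the step lies on the ray from $v$ through $vg_b$, and points towards the identity. In $w''$ it is replaced by a step away from the identity. Thus $w''$ has profile larger than $D$, and the claim follows.

We obtain $h_{(s)}\xi_w=h_{(t)}\xi_{\tilde w}$. By (\ref{EqIns}), the maps $h_{(s)}$ and $h_{(t)}$ are isometric on the bounded vectors of $H_w$ and $H_{\tilde w}$. Therefore
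\begin{equation}\label{EqTransfer}
\|\xi_w\|=\|\xi_{\tilde w}\|,\qquad \|F_{s_0,t_0}\xi_w\|=\|F_{s_0,t_0}\xi_{\tilde w}\|\quad\textrm{if }s,t\notin[s_0,t_0].
\end{equation}
Together with Lemma \ref{LemMoves}, the first equality proves the statement about the kernel.

\emph{Step 2: $F_{s,t}\xi_{w_D}=0$ for every arc $(s,t)$.} By induction, we may assume this for the arcs strictly inside $(s,t)$. Let $b$ be the colour of $(s,t)$ in $w_D$. Give the colour 3 to all arcs of colour $b$ which are not contained in $[s,t]$, and call the result $w^*$. If we do this one arc at a time, in decreasing order of left end points, each change is a move, because the preceding letters contain no 3. None of the changed positions lies in $[s,t]$. By (\ref{EqTransfer}), it is enough to show that $F_{s,t}\xi_{w^*}=0$, and we know that $F_{s',t'}\xi_{w^*}=0$ for the arcs $(s',t')$ strictly inside $(s,t)$.

Let $x\in B_\omega$ be self-adjoint of trace zero, with $B$ determined by the parity of $s$. The component at $w^*$ of the equation $\partial_{p_bx}\xi=0$ reads
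\[\sum_{(s',t')}(x_{(s')}-x_{(t')})\xi_{w^*}=0,\]
where the sum runs over the arcs of colour $b$ in $w^*$. For all of these, $s'$ has the parity of $s$. By Lemma \ref{LemFree}, the terms with $(s',t')\neq(s,t)$ vanish. Hence $x_{(s)}\xi_{w^*}=x_{(t)}\xi_{w^*}$. This extends linearly to all of $B_\omega$, so the same lemma gives $F_{s,t}\xi_{w^*}=0$.

\emph{Step 3: the rank.} Take an arc of the form $(s,s+1)$. The corresponding factor of $H_{w_D}$ is $X_a\otimes_M\bar X_a$ or $\bar X_a\otimes_NX_a$. It contains the trivial bimodule exactly once, since $X_a$ is irreducible. By Step 2, $\xi_{w_D}$ is therefore the image, under a fixed isometric bimodule map, of a central vector in the tensor product with these two factors deleted. That vector has the property of Step 2 for the remaining arcs. Continuing, we find that $\xi_{w_D}$ is the image of a central vector of $L^2(N)$ under a map which does not depend on $\xi$. The central vectors of $L^2(N)$ are the scalars.
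\end{proof}

The next lemma converts this bound into a statement about products of small twists.

\begin{Lem}\label{LemContr}
Fix $r$. For each admissible $h=(h_n)$, with $h_n$ self-adjoint, there is a contraction $\Phi_h$ of $C_r$ such that
\[\lim_{n\to\omega}\Pi[e^{-ih_n}\xi e^{ih_n}]=\Phi_h\Pi[\xi],\qquad\forall\xi\in M^{\odot r}.\]
For each $\varepsilon>0$, the closed semigroup generated by the $\Phi_h$ with $\|h\|\leq\varepsilon$ contains an operator of rank at most $\Cat_r$.
\end{Lem}

\begin{proof}
By (\ref{EqInner}) and admissibility, $[\xi]\mapsto([e^{-ih_n}\xi e^{ih_n}])_n$ defines an $N$-bimodular isometry $\iota_h:H_r\to H_r^\omega$. The bimodule map $\iota_0^*\iota_h$ commutes with $\Pi$. Let $\Phi_h$ be its restriction to $C_r$. The limit formula holds weakly, hence in norm, as $C_r$ is finite dimensional.

Let $\Psi$ have minimal Hilbert--Schmidt norm in the compact semigroup in question. Then every generator is isometric on the range of $\Psi$. So if $\eta$ lies in this range and $h$ is admissible, we have $\iota_{th}\eta\in\iota_0(H_r)$ for all small $t$. Differentiating at $t=0$ gives $\partial_h\eta\in\iota_0(H_r)$. But $\partial_h\eta$ is orthogonal to $\iota_0(H_r)$, because $h_n\to0$ weakly. Hence $\eta\in K_r$, and Proposition \ref{PropK} applies.
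\end{proof}

We also need an estimate for $E_N$ which survives unitary conjugation. Choose a function $\ell:J\to\{1,2,\ldots\}$ for which the sets $J_l=\{j\mid\ell(j)\leq l\}$ are finite, and
\[|\ell(g_aj)-\ell(j)|\leq1\quad(j\in J),\qquad \ell(i,n)=\ell(i,0)+n\quad(i\in I,\ n\in\mathbb N).\]
On the two copies of $G$ and on $I\times\{0\}$, one can take the number of the orbit in some enumeration plus the distance to a base point of that orbit. Put
\[A_l=M_3(\mathbb C)\otimes\bigotimes_{J_l}M_2(\mathbb C)\subset M.\]

Let $N_*\subset M$ be any subfactor of index $\lambda$, with Jones projection $e_{N_*}$, and let $\mathbf u=(u_1,\ldots,u_m)$ be a tuple of unitaries in $M$. The element $T=\frac\lambda m\sum_iu_ie_{N_*}u_i^*$ of the basic construction satisfies $E_M(T)=1$. We put
\begin{equation}\label{Eqd}
d(N_*,\mathbf u)=E_M((T-1)^2)=\frac{\lambda}{m^2}\sum_{i,j}u_iE_{N_*}(u_i^*u_j)u_j^*-1.
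\end{equation}
This is a positive element of $M$, of norm at most $\lambda$.

\begin{Lem}\label{LemGap}
Given $l$ and $\varepsilon>0$, there is $l'>l$ with the following property. Let $Z,u_1,\ldots,u_m$ be unitaries in $A_l$, and put $N_*=ZNZ^*$ and $d=d(N_*,\mathbf u)$. If $y\in M$ is orthogonal to $A_{l'}$ and commutes with the $u_i$, then
\begin{equation}\label{EqGap}
\|E_{N_*}(y)\|_2\leq(\rho+\varepsilon)\|y\|_2+(3\|y\|_2)^{1/2}\,\tau(dyy^*)^{1/4}.
\end{equation}
\end{Lem}

\begin{proof}
Put $q_a=Zp_aZ^*$ and $x_a=\frac1m\sum_iu_iq_au_i^*-\frac13\in A_l$. Let $q_a'$ be right multiplication by $q_a$ on $L^2(M)$. It belongs to $M'\cap\langle M,e_{N_*}\rangle$ and has trace $3\mu/\lambda=1/3$. Since $q_a'e_{N_*}=q_ae_{N_*}$, we get $x_a=E_M(q_a'(T-1))$. By the Schwarz inequality,
\begin{equation}\label{Eqxa}
x_a^2\leq d.
\end{equation}

Every $x\in L^2(P)$ is an orthogonal sum $\sum_Sx_S$ over the finite sets $S\subset J$, where $x_S$ has trace zero in each tensor factor in $S$ and is scalar in the others. For $S\not\subset J_l$, let $m(S)=\sum_{j\in S}(\ell(j)-l)_+$, and define a probability measure on $J$ by
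\[\nu_S(j)=1_S(j)(\ell(j)-l)_+/m(S).\]
Put $\nu_S=0$ for $S\subset J_l$. Define $V_jx=\sum_S\nu_S(j)^{1/2}x_S$, and let $V_j$ act entrywise on $L^2(M)$. Since $\nu_S$ only depends on $S\setminus J_l$, the maps $V_j$ are $A_l$-bimodular. Moreover $\sum_j\|V_jx\|_2^2=\|x\|_2^2$ for $x\perp A_l$.

If $l'>l$ and $S\not\subset J_{l'}$, then $m(S)>l'-l$ and
\[\sum_j|\nu_{g_aS}(j)-\nu_S(g_aj)|\leq2|S|/m(S).\]
Also $|S|\leq|J_{l+n}|+m(S)/n$ for every $n\geq1$. So we can choose $l'$ such that the right hand side above is at most $\varepsilon^2$ for all such $S$. Then
\begin{equation}\label{EqEquiv}
\sum_j\|V_j\theta_a(x)-\theta_a(V_{g_aj}x)\|_2^2\leq\varepsilon^2\|x\|_2^2,\qquad x\in L^2(P),\ x\perp A_{l'}.
\end{equation}

Now define $f,f_a\in l^2(J)$ by $f(j)=\|V_jy\|_2$ and $f_a(j)=\sqrt3\,\|q_aV_jy\|_2$. As $V_jy$ commutes with the $u_i$, we have $f_a(j)^2-f(j)^2=3\langle x_aV_jy,V_jy\rangle$. By the Cauchy--Schwarz inequality and (\ref{Eqxa}),
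\[\|f_a-f\|^2\leq\sum_j|f_a(j)^2-f(j)^2|\leq3\|x_ay\|_2\|y\|_2\leq3\|y\|_2\,\tau(dyy^*)^{1/2}.\]

Finally, put $\eta=Z^*yZ$ and $\zeta=\frac13\sum_a\theta_a(\eta_{aa})$. Then $\eta\perp A_{l'}$ and $\zeta\perp A_l$, and (\ref{EqExp}) gives $\|E_{N_*}(y)\|_2\leq\|\zeta\|_2$. Further,
\[\|V_j\eta_{aa}\|_2=\sqrt3\,\|q_a(V_jy)q_a\|_2\leq f_a(j),\qquad \frac13\sum_a\|\eta_{aa}\|_2\leq\|y\|_2.\]
Using (\ref{EqEquiv}) and $\rho(J)=\rho$, we obtain
\[\|\zeta\|_2\leq\Big\|\frac13\sum_ag_af_a\Big\|+\varepsilon\|y\|_2\leq\rho\|f\|+\max_a\|f_a-f\|+\varepsilon\|y\|_2.\]
Since $\|f\|=\|y\|_2$, this proves (\ref{EqGap}).
\end{proof}

We can now form the infinite product. Let $\mathscr E$ be the set of trace preserving unital $^*$-homomorphisms $\beta:N\to M$. We view them as isometries $L^2(N)\to L^2(M)$, and give $\mathscr E$ the strong$^*$ topology, which is completely metrizable. The projection $E_{\beta(N)}=\beta\beta^*$ depends strongly continuously on $\beta$.

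\begin{Theorem}\label{TheoLimit}
There are unitaries $z_k\in\bigcup_lA_l$ with $\|z_k-1\|\to0$ such that, with $Z_k=z_1\cdots z_k$, the maps $\beta_k=\mathrm{Ad}\,Z_k|_N$ converge to some $\beta\in\mathscr E$, and $\widetilde N=\beta(N)$ is an $A_\infty$-subfactor of $M$ of index $\lambda$.

Moreover, write $N_k=Z_kNZ_k^*$, $E_k=E_{N_k}$ and $\widetilde E=E_{\widetilde N}$. Then there are integers
\[l_{k-1}<l(k,0)<l(k,1)<\cdots<l(k,4^k)=l_k\qquad(k\geq1,\ l_0=0)\]
with the following properties, the norms being operator norms on $L^2(M)$.
\begin{enumerate}
\item[(a)] $Z_k\in A_{l_k}$, and (\ref{EqGap}) holds with $N_*=N_k$ and $\varepsilon=2^{-k}$ whenever the $u_i$ lie in $A_k$ and $y\perp A_{l(k,0)}$ commutes with them.
\item[(b)] $\|(1-E_{A_{l(k,i+1)}})E_kE_{A_{l(k,i)}}\|\leq2^{-k}$ for $0\leq i<4^k$.
\item[(c)] $\|(\widetilde E-E_k)E_{A_{l_k}}\|\leq2^{-k}$.
\end{enumerate}
\end{Theorem}

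\begin{proof}
Put $Z_0=1$. We represent each admissible $h$ by self-adjoint elements $h_n\in\bigcup_lA_l$ with $\|h_n\|\leq\|h\|$. Suppose that $Z_k$ is given and that we take $z_{k+1}=e^{ih_n}$. Then
\[\beta_{k+1}(x)=Z_ke^{ih_n}xe^{-ih_n}Z_k^*,\qquad\beta_{k+1}^*(y)=E_N(e^{-ih_n}Z_k^*yZ_ke^{ih_n}).\]
By admissibility, $\beta_{k+1}\to\beta_k$ in $\mathscr E$ as $n\to\omega$. All our steps will be of this form. We can therefore make the distances between consecutive $\beta_k$ summable, so that the limit $\beta$ exists. At each stage $k$, we can also prescribe a neighbourhood of $\beta_k$ in which $\beta$ is to lie.

Once $Z_k$ is chosen, we choose $l(k,0)$ by Lemma \ref{LemGap} so that (a) holds. We then choose the $l(k,i)$ successively so that (b) holds, which is possible because the $A_l$ are finite dimensional with dense union. Next we prescribe a neighbourhood of $\beta_k$ which guarantees (c), as well as
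\begin{equation}\label{EqJones}
\|(\widetilde E-E_k)(Z_keZ_k^*)\|_2\leq2^{-k},
\end{equation}
where $e\in M$ is a fixed projection with $E_N(e)=\lambda^{-1}$.

It remains to say which admissible elements are used. Fix a norm $|\cdot|$ on each $M^{\odot r}$, and a sequence $(r_n)$ in which every positive integer occurs infinitely often. We proceed in rounds. Suppose that round $n$ starts at stage $k$, and put $r=r_n$. Let $\Psi$ be the operator of rank at most $\Cat_r$ given by Lemma \ref{LemContr} for $\varepsilon=1/n$. The space
\[Y_n=\{\xi\in A_n^{\odot r}\mid\Psi\Pi[Z_k^*\xi Z_k]=0\}\]
has codimension at most $\Cat_r$ in $A_n^{\odot r}$. Approximate $\Psi$ by a product $\Phi_{h^m}\cdots\Phi_{h^1}$, with $m\geq1$ and each $h^i$ admissible of norm at most $1/n$. Use $h^1,\ldots,h^m$ for the next $m$ steps. By the limit formula of Lemma \ref{LemContr}, the approximation and the steps can be chosen such that
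\[\|\Pi[Z_{k+m}^*\xi Z_{k+m}]\|<|\xi|/n,\qquad 0\neq\xi\in Y_n.\]
Since $\Pi$ is a strong limit of averages, there are unitaries $v_1,\ldots,v_p\in N$ such that $\gamma=\beta_{k+m}$ satisfies
\[\Big\|\frac1p\sum_i\gamma(v_i)[\xi]_{\gamma(N)}\gamma(v_i)^*\Big\|<|\xi|/n,\qquad0\neq\xi\in Y_n.\]
By (\ref{EqInner}) and the finite dimensionality of $Y_n$, this is an open condition on $\gamma\in\mathscr E$. We prescribe that it hold for $\beta$, and end the round.

This completes the construction. Each $N_k$ has index $\lambda$ and $E_k\to\widetilde E$ strongly, so (\ref{EqPP}) gives $[M:\widetilde N]\leq\lambda$. Applying (\ref{EqPP}) to $Z_keZ_k^*$ and using (\ref{EqJones}) gives the reverse inequality.

By the condition imposed in round $n$, we have $\|\Pi_{\widetilde N}[\xi]_{\widetilde N}\|\leq|\xi|/n$ on $Y_n$. Suppose that $\dim C_r(\widetilde N)>\Cat_r$ for some $r$. By density, some $A_{n_0}^{\odot r}$ then contains a subspace of dimension $\Cat_r+1$ on which $\|\Pi_{\widetilde N}[\xi]_{\widetilde N}\|\geq\delta|\xi|$, with $\delta>0$. This subspace meets $Y_n$ non-trivially whenever $n\geq n_0$ and $r_n=r$. Hence $\delta\leq1/n$ for infinitely many $n$, which is absurd.
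\end{proof}

Note that the product $\prod_kz_k$ itself cannot converge, since $\widetilde N$ is irreducible and $N$ is not. Our last task is to compute the angle.

\begin{Theorem}\label{TheoAngle}
The $A_\infty$-subfactor $\widetilde N\subset M$ satisfies $\kappa(\widetilde N\subset M)=\rho$.
\end{Theorem}

\begin{proof}
We will use that $\|E_{k+1}-E_k\|\leq4\|z_{k+1}-1\|\to0$ on $L^2(M)$.

We first prove that $\kappa\geq\rho$. Let $f\in l^2(I)$ be a finitely supported unit vector, and let $o_j$ be the matrix $\mathrm{diag}(1,-1)$ placed in the tensor factor $j\in J$. The elements $y_n=1\otimes\sum_if(i)o_{(i,n)}$ form a bounded central sequence with $\tau(y_n)=0$ and $\|y_n\|_2=1$. Since $P_1\subset Q$, formula (\ref{EqExp}) gives $\|E_N(y_n)\|_2=\|\frac13\sum_ag_af\|$.

There is a constant $C$ with $y_n\in A_n'\cap A_{n+C}$ for all $n$. For large $n$, let $k$ be maximal with $l_k\leq n$. Then $y_n$ commutes with $Z_k$, so $\|E_k(y_n)\|_2=\|E_N(y_n)\|_2$. Also $l_{k+2}>n+4^{k+2}\geq n+C$. By (c),
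\[\|\widetilde E(y_n)-E_k(y_n)\|_2\leq2^{-k-2}+\|E_{k+2}-E_k\|\to0.\]
Taking the supremum over $f$ gives $\kappa\geq\rho$.

For the converse, fix $\delta>0$. As $\widetilde N$ is irreducible, $M'\cap\langle M,e_{\widetilde N}\rangle=\mathbb C$. So $\lambda^{-1}$ lies in the $\|\cdot\|_2$-closed convex hull of the $ue_{\widetilde N}u^*$, with $u$ unitary in $M$. By density, there is a tuple $\mathbf u$ of unitaries in some $A_l$ such that $\widetilde d=d(\widetilde N,\mathbf u)$ satisfies $\|\widetilde d\|_2^2\leq\lambda\tau(\widetilde d)\leq\delta^2$. Put $d_k=d(N_k,\mathbf u)$. By (\ref{Eqd}) and (c), we have $\|d_k-\widetilde d\|_2\leq\lambda2^{-k}$ for $k\geq l$.

Let $k_0\geq l$, and let $y\in A_{l_{k_0}}'\cap M$ satisfy $\tau(y)=0$ and $\|y\|\leq1$. Below, $o(1)$ denotes a quantity which tends to zero as $k_0\to\infty$, uniformly in $y$. For each $k\geq k_0$, orthogonality gives an $i<4^k$ such that $n_k=l(k,i)$ and $n_k'=l(k,i+1)$ satisfy
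\[\|E_{A_{n_k'}}(y)-E_{A_{n_k}}(y)\|_2\leq2^{-k}.\]
Put $y^{(k)}=E_{A_{n_k}}(y)$ and $y_k=y^{(k+1)}-y^{(k)}$. Then $y^{(k_0)}=0$, and $y=\sum_{k\geq k_0}y_k$ is an orthogonal sum of elements commuting with $A_l$.

By (c) and (b), the vector $\widetilde E(y^{(k)})$ is within $2\cdot2^{-k}$ of a vector of norm at most one in $A_{n_k'}$. By the choice of $i$, it follows that $|\langle\widetilde E(y^{(k)}),y_k\rangle|\leq3\cdot2^{-k}$. Hence
\[\|\widetilde E(y)\|_2^2=\sum_k\|\widetilde E(y_k)\|_2^2+2\,\mathrm{Re}\sum_k\langle\widetilde E(y^{(k)}),y_k\rangle=\sum_k\|\widetilde E(y_k)\|_2^2+o(1).\]
Since $y_k\in A_{l_{k+1}}$, property (c) also gives
\[\|\widetilde E(y_k)\|_2\leq\|E_k(y_k)\|_2+(2^{-k-1}+\|E_{k+1}-E_k\|)\|y_k\|_2.\]
Now apply (a) to each $y_k$. By the triangle inequality in $l^2$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{EqAlmost}
\|\widetilde E(y)\|_2\leq\rho\|y\|_2+\sqrt3\Big(\sum_k\tau(d_ky_ky_k^*)\Big)^{1/4}+o(1).
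\end{equation}

To bound the last sum, note that for fixed $k$ the elements $y_k^*y_j$ with $j\geq k$ are mutually orthogonal. Therefore
\[\Big\|\sum_ky_ky_k^*\Big\|_2^2\leq2\sum_k\sum_{j\geq k}\|y_k^*y_j\|_2^2=2\sum_k\|y_k^*(y-y^{(k)})\|_2^2\leq8.\]
As $\|y_ky_k^*\|_2\leq2$, we get
\[\sum_k\tau(d_ky_ky_k^*)\leq\sqrt8\,\|\widetilde d\|_2+2\sum_k\|d_k-\widetilde d\|_2\leq\sqrt8\,\delta+o(1).\]
So (\ref{EqAlmost}) yields $\|\widetilde E(y)\|_2\leq\rho\|y\|_2+3\delta^{1/4}+o(1)$.

Finally, let $(x_n)$ be a central sequence of trace zero in the unit ball of $M$. For each fixed $k_0$, the $\|\cdot\|_2$-distance from $x_n$ to its expectation onto $A_{l_{k_0}}'\cap M$ tends to zero. Letting $n\to\infty$, then $k_0\to\infty$, and then $\delta\to0$, we obtain
\[\limsup_n\big(\|\widetilde E(x_n)\|_2-\rho\|x_n\|_2\big)\leq0.\]
By scaling, this holds for every bounded central sequence of trace zero. Hence $\kappa\leq\rho$.
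\end{proof}

Theorem 1.1 of \cite{HL} states that every real number $\mu\geq16$ is the index of an irreducible subfactor of $R$. Letting $\rho$ and $\mu$ vary in Theorems \ref{TheoLimit} and \ref{TheoAngle}, we arrive at the announced result.

\begin{Cor}\label{CorMain}
Let $\lambda\geq144$ be a real number or, more generally, let $\lambda$ be nine times the index of an irreducible finite index subfactor of $R$. Then $\kappa$ takes every value in $[2\sqrt2/3,1]$ on the $A_\infty$-subfactors of $R$ of index $\lambda$. In particular, $R$ has continuum many pairwise non-isomorphic irreducible subfactors of index $\lambda$ with Temperley--Lieb--Jones standard invariant.
\end{Cor}

\emph{Remarks:} 1. If $\rho<1$, then $\widetilde N$ contains no non-trivial central sequence of $M$. So the inclusion $\widetilde N\subset M$ is not isomorphic to its tensor product with $R$.

2. The number 9 comes from the use of three colours. With only two, the group $G$ would be amenable, and $\rho(I)$ would always equal 1. Our argument says nothing about the indices below 144 which are not of the form $9\mu$, and it does not decide Popa's conjecture for general non-amenable standard invariants.

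\end{document}
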